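# The tightness threshold of semidefinite liftings for angular synchronization

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maximum likelihood estimator for angular synchronization maximizes a random linear function over the complex cut polytope $\mathrm{CUT}^n_\infty$. We determine the largest Gaussian noise level at which a semidefinite relaxation of polynomial size can return this estimator exactly: it is $\sigma=2\sqrt{n/\log n}$. Below this level, the fourth Lasserre lifting is tight with high probability. Above it, every semidefinite relaxation of size at most $\exp(n^\delta)$ fails with high probability. In particular, no lifting of fixed order is tight at a constant signal-to-noise ratio.

**Keywords.** complex cut polytope, angular synchronization, Lasserre hierarchy, semidefinite extended formulations, sharp threshold

**MSC2020 codes.** 90C22, 90C23, 60B20, 68Q17

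## 1 Introduction

Angular synchronization is the problem of estimating $n$ phases from measurements of their differences, corrupted by noise of level $\sigma$. Nontrivial estimation is possible for $\sigma<\sqrt n$. The maximum likelihood estimator (MLE) solves an optimization problem over $\mathrm{CUT}^n_\infty$ that is NP-hard in general. Semidefinite relaxations are nevertheless often *tight*: they return the MLE together with a proof of its optimality. Explaining this was posed as an open problem in [2].

Bandeira, Boumal and Singer [1] proved that the elliptope is tight for $\sigma=O(n^{1/4})$. Zhong and Boumal [20] extended this to $\sigma\le c_0\sqrt{n/\log n}$, for a small constant $c_0$. Sinjorgo, Sotirov and Anjos [19] studied stronger liftings. For $n=25$, their second lifting was tight in every trial up to $\sigma=\frac43\sqrt n$. This suggests that liftings might remove the logarithm.

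We show that they cannot, and we find the exact threshold (Theorem 1). Roughly $k=ne^{-n/\sigma^2}$ coordinates of the MLE are only weakly held in place. Moving them produces a $k$-dimensional space of forces on the other coordinates. A certificate must show that these forces cannot concentrate on about $k$ coordinates, and this becomes impossible at $k=n^{3/4}$.

The same exponent appears in the low-degree threshold of Mao and Wein [17] for sparse vectors in random subspaces, and in the certificates of Diakonikolas et al. [8]. Those results do not give exact optimality certificates at a data-dependent point. Known sum-of-squares lower bounds for random quadratic forms [10, 14, 18] concern pure noise, whereas ours holds up to a diverging signal-to-noise ratio.

Section 2 states the main theorem. Sections 3–5 prove tightness, and Sections 6 and 7 prove the lower bound. Section 8 lists open problems. A scalar computation is placed in the appendix.

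### 1.1 Notation

We write $\mathcal B_\infty$ for the unit circle, $\odot$ for the entrywise product, and $\Pi=I-\mathbf 1\mathbf 1^\top/n$. The norms $\|\cdot\|$ and $\|\cdot\|_F$ are the Euclidean (or spectral) and Frobenius norms. The relation $a\lesssim b$ means $a\le n^{o(1)}b$, and w.h.p. means with probability $1-o(1)$.

For real polynomials in $\mathrm{Re}\,u$ and $\mathrm{Im}\,u$, we write $f\preceq g$ if $g-f$ agrees on $\mathcal B_\infty^n$ with a sum of squares of polynomials of degree at most four. For polynomials, $f\lesssim g$ means $f\preceq n^{o(1)}g$.

## 2 Preliminaries

Let $\mathrm{CUT}^n_\infty=\mathrm{Conv}\{xx^*:x\in\mathcal B_\infty^n\}$. Fix $c\in\mathcal B_\infty^n$ and let
$$C=cc^*+\sigma\sqrt n\,W,\qquad \lambda=\sqrt n/\sigma .$$
Here $W$ is a GUE matrix, with density proportional to $\exp(-\frac n2\|W\|_F^2)$. Thus the off-diagonal entries of $\sqrt nW$ are standard complex Gaussians.

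A *semidefinite relaxation of size $N$* is a set $\mathcal K\supseteq\mathrm{CUT}^n_\infty$ that is a linear image of an affine section of the positive semidefinite (PSD) cone of order $N$. It may depend on $c$ and $\sigma$, but not on $W$. Put
$$\mathrm{val}_{\mathcal K}(C)=\sup_{X\in\mathcal K}\langle C,X\rangle,\qquad \mathrm{opt}(C)=\max_{x\in\mathcal B_\infty^n}x^*Cx .$$
We call $\mathcal K$ *tight* if these values agree. Almost surely, $\langle C,\cdot\rangle$ has a unique maximizer on any given compact convex set. A tight compact relaxation therefore returns the MLE.

The *fourth lifting* [15] consists of the matrices $(\mathcal L(u_i\bar u_j))_{i,j}$, where $\mathcal L$ is a linear functional on polynomials of degree at most eight with $\mathcal L(1)=1$ and $\mathcal L(f)\ge0$ for all $f\succeq0$. It has size $O(n^4)$ and is contained in the elliptope.

**Theorem 1.** *Fix $\gamma>0$.*

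1. *If $\sigma^2\le(4-\gamma)n/\log n$, then the fourth lifting is tight w.h.p.*
2. *There is $\delta>0$ with the following property. If $\sigma^2\ge(4+\gamma)n/\log n$ and $\mathcal K$ is a semidefinite relaxation of size at most $\exp(n^\delta)$, then w.h.p.*
$$\mathrm{val}_{\mathcal K}(C)-\mathrm{opt}(C)\ \ge\ \sigma n^{3/2}e^{-\lambda^2}(2+\lambda)^{-O(1)}>0 .$$

### 2.1 Gaussian estimates

Let $\mathsf G$ be a standard Gaussian matrix with $p$ columns, let $g_i$ be independent standard Gaussians, and let $R$ and $M_i$ be fixed matrices. All dimensions are polynomial in $n$. We use the standard bounds
$$\|R\mathsf G\|\lesssim\|R\|_F+\sqrt p\|R\|,\qquad \|\mathsf G^*R\mathsf G-(\mathrm{tr}R)I\|\lesssim\sqrt p\|R\|_F+p\|R\|,\tag{1}$$
and the noncommutative Khintchine inequality
$$\Big\|\sum g_iM_i\Big\|^2\lesssim\Big\|\sum M_iM_i^\top\Big\|+\Big\|\sum M_i^\top M_i\Big\|.\tag{2}$$
Every fixed moment of the implied random factors is $n^{o(1)}$. This property survives conditional expectation, and it makes the failure probabilities smaller than any fixed power of $n$.

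Let $T$ be a real centered Gaussian matrix whose entries have joint covariance at most $\tau I$. Then
$$T\otimes T-\mathbb E(T\otimes T)=\mathbb E[X\otimes Y+Y\otimes X\mid T],\tag{3}$$
where $X,Y$ are independent and have independent $N(0,\tau)$ entries. To see this, take an independent copy $\tilde T$ and add independent Gaussian matrices to $(T\pm\tilde T)/\sqrt2$. Adding independent noise also extends the first bound in (1) to $T/\sqrt\tau$.

## 3 The structure of local maximizers

In Sections 3–5 we assume the hypothesis of Theorem 1(1). Put $\varepsilon=1/\lambda$ and $H=cc^*/n+\varepsilon W$. The elliptope is tight w.h.p. for $\sigma\le c_0\sqrt{n/\log n}$ by [20], so we may assume $\varepsilon^{-2}=\Theta(\log n)$. Fix $\theta,\delta\in(0,1/10)$ with
$$e^{-(1-\theta)^2/\varepsilon^2}\le n^{-1/4-2\delta},\tag{4}$$
and let $k=2^L$ be the largest power of two not exceeding $n^{3/4-\delta}$.

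For $x\in\mathcal B_\infty^n$, define
$$M=\mathrm{Diag}(\bar x)H\,\mathrm{Diag}(x),\quad y=\bar x\odot c,\quad d=M\mathbf 1,\quad D=\mathrm{Diag}(d).$$
The point $x$ is stationary exactly when $d$ is real. In that case
$$f(u):=x^*Hx-(x\odot u)^*H(x\odot u)=u^*(D-M)u\qquad(u\in\mathcal B_\infty^n).$$
Let $A$ be the restriction of $D-\mathrm{Re}M$ to $\mathcal V=\mathbf 1^\perp\subset\mathbb R^n$. A *peak* is a stationary point with $A\succ0$, taken modulo a global phase. It is *certified* if $f\succeq0$.

Consider the map $(x,M)\mapsto H$, defined for $x_n=1$ and $M\mathbf 1$ real. Since $\mathrm{Im}(i[\mathrm{Diag}(s),M]\mathbf 1)=(D-\mathrm{Re}M)s$, its Jacobian is a constant multiple of $|\det A|$. By Sard's theorem, the MLE is almost surely a peak. Peaks are isolated solutions of a quadratic system in $O(n)$ real variables, so there are at most $e^{O(n)}$ of them by the Milnor–Thom bound.

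Let $\mathbb P^*(\mathcal A)$ be the expected number of peaks with property $\mathcal A$, divided by the expected number of all peaks. Almost surely at most one peak is certified. Hence
$$\mathbb P(\text{the fourth lifting is tight})\ge\mathbb P^*(\text{certified}).\tag{5}$$

We compute $\mathbb P^*$ by the area formula, using the coordinates $(\Pi M\Pi,d)$ for $M$. Give $y$ a uniform global phase. After adjoining independent Gaussians, we may write
$$\Pi M\Pi=\Pi(yy^*/n+\varepsilon G)\Pi .$$
With respect to Haar $\times$ Lebesgue $\times$ GUE measure, $(y,d,G)$ then has density proportional to
$$e^{-V/\varepsilon^2}\det(A)\,1_{A\succ0},\qquad V=\|d-\bar y_0y\|^2-\tfrac n2(d_0-|y_0|^2)^2,\tag{6}$$
where $y_0=\mathbf 1^\top y/n$ and $d_0=\mathbf 1^\top d/n$.

Put $\chi=\frac{\varepsilon^2}{2n}\mathrm{tr}A^{-1}$, and let $d_{(i)}$ be the $i$th smallest entry of $d$.

**Lemma 2.** *There is a constant $C_1$ such that, with $\mathbb P^*$-probability $1-o(1)$,*
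$$\|\Pi y\|^2\le C_1\varepsilon^2n,\qquad \|A^{-1}\|_F^2\le C_1n,\qquad d_{(i)}\ge\chi+\tfrac\theta2\sqrt{\min(i,k)/k}\ \text{ for all }i.\tag{7}$$

*Proof.* **Rough bounds** (compare [7]). The bound on the number of peaks and the Gaussian tail of $\|W\|$ give $\|W\|=O(1)$ under $\mathbb P^*$, both in mean and w.h.p. On this event, $\|d-\bar y_0y\|=O(\varepsilon\sqrt n)$ and $d_j\ge M_{jj}\ge-O(\varepsilon)$.

Rotate so that $y_0\ge0$, and write $y=p+iq$. Testing $D-\mathrm{Re}M\succeq0$ on $p$ and $q$ gives
$$0\le ny_0^2-\|\mathrm{Re}\,yy^*\|_F^2/n+O(\varepsilon n).$$
Hence $y_0^2\ge\frac12-O(\varepsilon)$. It follows that $q$ and the negative part $p_-$ of $p$ have norm $O(\varepsilon\sqrt n)$. Since $|y_j-1|\le2(|q_j|+(p_j)_-)$, there is $\omega\in\mathcal B_\infty$ with
$$\|y-\omega\mathbf 1\|+\|d-\mathbf 1\|=O(\varepsilon\sqrt n).\tag{8}$$

Integrating (6) by parts in the direction $d\mapsto d+t\mathbf 1$ gives
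$$\mathbb E^*\mathrm{tr}A^{-1}=\varepsilon^{-2}n\,\mathbb E^*(d_0-|y_0|^2)=O(n/\varepsilon).$$
So $\mathrm{tr}A^{-1}\le n\varepsilon^{-3/2}$ w.h.p.

**One coordinate.** Let $b_j$ be the normalized $j$th column of $\Pi$. Let $A_j$ be the restriction of $A$ to $\mathcal V_j=\{s\in\mathcal V:s_j=0\}$, and let $a$ be the projection of $Ab_j$ onto $\mathcal V_j$. Then
$$\det A=\rho_j\det A_j,\qquad \rho_j=b_j^\top Ab_j-a^\top A_j^{-1}a .$$
Condition on everything except $y_j$, $d_j$ and the column $(\mathrm{Re}\,G)b_j$. This determines $A_j$. By the rough bounds, we may assume that (8) holds off coordinate $j$ and that $\mathrm{tr}A_j^{-1}\le n\varepsilon^{-3/2}$. Under the reference measure,
$$b_j^\top Ab_j=(1-\tfrac1n)d_j+\tfrac{\varepsilon}{\sqrt n}g_0+O(\tfrac1n),\qquad a=\tfrac{\varepsilon}{\sqrt{2n}}(g+g').$$
Here $g_0$ and $g$ are standard Gaussian, $\|g'\|=O(1)$, and neither $g'$ nor the error term depends on $d_j$, $g_0$ or $g$.

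For $|d_j|\le2$, (8) gives $V=\text{const}+|d_j-\bar\omega y_j|^2+O(\varepsilon)$. When $|d_j-1|\le\varepsilon$ and $|y_j-\omega|\le\varepsilon$, we have $\rho_j\ge1/2$ with Gaussian probability at least $1/2$. Therefore, for $|d_j|\le2$, the normalized conditional density is at most
$$n^{o(1)}(\rho_j)_+\exp(-|d_j-\bar\omega y_j|^2/\varepsilon^2).$$

Call $j$ *soft* if $d_j\le\theta$. The rough bounds then give $|d_j|\le\theta$ and $\rho_j\le1$. By (4), the conditional probability that $|d_j|\le\theta$ and $\rho_j\le r$ is $\lesssim n^{-1/4-2\delta}r^2$. Markov's inequality at dyadic $r\in[1/n,1]$ shows that w.h.p.
$$\#\{j\text{ soft}:\rho_j\le r\}\le n^{-\delta/2}kr^2\qquad\text{for all }r>0.\tag{9}$$
The same density bound and (1) show that, w.h.p., every soft $j$ satisfies
$$|g_0|\lesssim1,\qquad \Big|a^\top A_j^{-1}a-\tfrac{\varepsilon^2}{2n}\mathrm{tr}A_j^{-1}\Big|\lesssim\frac{\|A^{-1}\|_F}{n},\qquad \|A_j^{-1}a\|^2\lesssim\frac{\|A^{-1}\|_F^2}{n}.\tag{10}$$
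Here we used $\|A_j^{-1}\|_F\le\|A^{-1}\|_F$, which follows from interlacing.

**Conclusion.** Since $\|\Pi M\Pi\|=O(\varepsilon)$, we have $\frac\theta2I\preceq A+2\theta\sum_{j\text{ soft}}b_jb_j^\top$ on $\mathcal V$. Take the inner product with $A^{-2}$, and use $\|A^{-1}b_j\|^2=(1+\|A_j^{-1}a\|^2)/\rho_j^2$. By (9) and (10),
$$\tfrac\theta2\|A^{-1}\|_F^2\le\sqrt n\|A^{-1}\|_F+k\big(1+\|A^{-1}\|_F^2/n\big).$$
Thus $\|A^{-1}\|_F^2=O(n)$. Interlacing and (10) now give $|d_j-\chi-\rho_j|\lesssim n^{-1/2}$ for soft $j$. Together with (9) and $\chi=o(1)$, this proves the last claim. ∎

**Lemma 3.** *Suppose that an event $\mathcal A$ implies (7), and has probability $o(1)$ when $(y,d)$ is fixed and $G$ is GUE, uniformly in $(y,d)$. Then $\mathbb P^*(\mathcal A)=o(1)$.*

*Proof.* Fix $(y,d)$ and put $J=\det(A)1_{A\succ0}$. Let $\phi=\sqrt J\,\psi(\|A^{-1}\|_F^2/n)$, where $\psi$ is a smooth cutoff equal to $1$ on $[0,C_1]$ and to $0$ beyond $2C_1$.

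On the support of $\phi$, the gradients of $\log\det A$ and $\|A^{-1}\|_F^2/n$ in standard Gaussian coordinates are $O(\varepsilon)$. The Gaussian Poincaré inequality gives $\mathrm{Var}\,\phi=O(\varepsilon^2)\mathbb EJ$. Hence
$$\mathbb E[J1_{\mathcal A}]\le2\,\mathrm{Var}\,\phi+2\,\mathbb P(\mathcal A)\,\mathbb EJ=o(\mathbb EJ).$$
Now integrate over $(y,d)$ using (6). ∎

## 4 A sum-of-squares bound for a random cubic form

The next lemma is where the exponent $3/4$ enters. Put $\kappa=n^{-2\delta}$.

**Lemma 4.** *Let $1\le K\le N\le n$ satisfy $K^2/N^{3/2}\le\kappa$ and $K/N\le\kappa$. Let $T,T'$ be real, centered, jointly Gaussian matrices with at most $N$ rows and $2K$ columns, and with joint covariance of norm $\lesssim1/N$. With probability $1-O(n^{-10})$, the following holds.*

*Let $\zeta_j$ (complex), $\beta$ (real) and the entries of $O(\log n)$ real vectors $v_m$ be polynomials of degree at most two. Let $\rho_m\in(0,1]$. Suppose that*
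$$0\preceq\beta,\qquad|\zeta_j|^2\preceq4,\qquad|\zeta_j|^2\preceq\beta-2\,\mathrm{Re}\,\zeta_j,\qquad\|v_m\|^2\lesssim K\rho_m^2,$$
*with certificates of degree at most four. Suppose also that each $m$ satisfies at least one of the following:*

*(a) $v_m$ is supported on the first $O(K\rho_m^2)$ coordinates;*

*(b) $K^3\rho_m\le\kappa N^2$.*

*Put $t=T\sum v_m$, $w=T'\sum v_m$, $e=\zeta-it$ and $\mathcal D=\|e\|^2+\sum\rho_m\|v_m\|^2$. Then*
$$\sum_jw_j|\zeta_j|^2\lesssim\kappa^{1/4}\mathcal D+\kappa^{-1/4}\beta\sum_m\|v_m\|^2 .$$

*Proof.* We first prove two sum-of-squares inequalities in formal variables $z,v,v'$ for the concatenated matrix $\mathsf T=[T\ T']$:
$$\|\mathsf Tv\|_4^4\lesssim\Big(\frac{K^2}{N^2}+\frac1N\Big)\|v\|^4,\tag{11}$$
$$\pm\sum_jz_j(\mathsf Tv)_j(\mathsf Tv')_j\lesssim\alpha\|v\|^2+\frac1\alpha\Big[\frac\kappa K\|z\|^2\|v'\|^2+\frac{k_0}N\|z\|_4^4+\frac{\kappa^2}K\|v'\|^4\Big].\tag{12}$$
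In (12), $\alpha>0$ is arbitrary and $v$ is supported on a prescribed set of $k_0$ coordinates. Inequality (11) is a version of the $2\to4$ norm bound of [4].

The covariance $\Omega_j$ of each row has norm $\lesssim1/N$. Cauchy–Schwarz gives
$$\sum_j(v^\top\Omega_jv)^2\lesssim\|v\|^4/N,\qquad\Big\|\sum_jz_j\Omega_jv'\Big\|^2\lesssim\|z\|^2\|v'\|^2/N.$$
By (3), we may therefore replace the two copies of $\mathsf T$ in $(\mathsf Tv)_j(\mathsf Tv')_j$ by independent matrices $X,Y$ with independent $N(0,1/N)$ entries. Denote their rows by $x_j,y_j$. Applying (2) conditionally on $Y$ to the matrix with rows $x_j\otimes y_j$ gives
$$\|XX^\top\odot YY^\top\|\lesssim K^2/N^2+1/N.\tag{13}$$
This proves (11).

For (12), keep only the $k_0$ relevant columns of $X$. The left side is at most $\alpha\|v\|^2+\alpha^{-1}\|X^\top(z\odot Yv')\|^2$, and
$$\|X^\top(z\odot Yv')\|^2=\tfrac{k_0}N\|z\odot Yv'\|^2+(z\otimes v')^\top\mathcal M(z\otimes v').$$
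Here $\mathcal M$ has $(i,j)$ block $(XX^\top-\frac{k_0}NI)_{ij}\,y_jy_i^\top$. The order $y_jy_i^\top$ is essential.

By (3), we may replace $XX^\top-\frac{k_0}NI$ by $X\tilde X^\top$, with $\tilde X$ an independent copy. Apply (2) in $X$. The two variance terms are
$$\frac1N\max_i\|y_i\|^2\Big\|\sum_j\|\tilde x_j\|^2y_jy_j^\top\Big\|\qquad\text{and}\qquad\frac1N\|\tilde X\tilde X^\top\odot YY^\top\|\,\|Y\|^2.$$
By (13), $\|\mathcal M\|\lesssim K/N^{3/2}+1/N\lesssim\kappa/K$. Finally, $\|z\odot Yv'\|^2\preceq\|z\|_4^4+\|Yv'\|_4^4$ and
$$\frac KN\Big(\frac{K^2}{N^2}+\frac1N\Big)\le\frac{2\kappa^2}K.\tag{14}$$
This proves (12).

Let $a_m$ stand for either $Tv_m$ or $T'v_m$. We claim that
$$\pm\sum_jz_ja_{m,j}a_{m',j}\lesssim\sqrt\kappa\,\mathcal D\qquad\text{for }z\in\{a_{m''},\mathrm{Re}\,e,\mathrm{Im}\,e\}.\tag{15}$$
Order the factors so that $\rho_{m'}\le\rho_m$, and so that $\rho_{m'}\le\rho_{m''}\le\rho_m$ in the first case. By (11) and (14), $\frac KN\|a_m\|_4^4\lesssim\kappa^2\rho_m\mathcal D$.

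Use (12) with $v=v_m$, $v'=v_{m'}$ and $\alpha=\sqrt\kappa\rho_m$. The first and third terms in the bracket are $\lesssim\kappa\rho_m\mathcal D$. The same holds for the middle term if $z=a_{m''}$.

Now let $z$ come from $e$. From $|e_j|^2\preceq8+2t_j^2$ we get $|e_j|^4\preceq16|e_j|^2+4t_j^4$, so $\frac KN\|z\|_4^4\lesssim\kappa\mathcal D$. This bounds the middle term when $m$ satisfies (a).

If $m$ satisfies (b), then so does $m'$, and (11) gives $\|a_m\|_4^4+\|a_{m'}\|_4^4\lesssim\kappa\mathcal D$. In this case we bound the sum in (15) directly by $\sqrt\kappa\|z\|^2+\kappa^{-1/2}(\|a_m\|_4^4+\|a_{m'}\|_4^4)$. This proves (15).

To finish, write $|\zeta_j|^2=\mathrm{Re}(\bar\zeta_je_j)+t_j\,\mathrm{Im}\,e_j+t_j^2$. The last two terms are covered by (15). Since $\mathrm{Re}\,\zeta=\mathrm{Re}\,e$, the first satisfies
$$\sum_jw_j\mathrm{Re}(\bar\zeta_je_j)\preceq\kappa^{1/4}\|e\|^2+\kappa^{-1/4}\sum_jw_j^2(\beta-2\,\mathrm{Re}\,e_j).$$
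Apply (15) once more, together with $\|T'\|\lesssim1$. ∎

## 5 Tightness of the fourth lifting

By (5) and Lemmas 2 and 3, it suffices to fix $(y,d)$, let $G$ be GUE, and show that w.h.p. the conditions $A\succ0$ and (7) imply $f\succeq0$. Each Gaussian estimate below is applied conditionally on the indicated submatrix. We never condition on (7).

### 5.1 Eliminating one scale at a time

Order the coordinates so that $d$ is increasing. Put $I_l=\{2^l,\dots,2^{l+1}-1\}$ for $0\le l<L$, put $I_L=\{k,\dots,n\}$, and let $r_l=\sqrt{2^l/k}$. Subscripts such as $l$, $<l$ and $\ge l$ refer to these blocks.

Let $S=D-\varepsilon G$ and $R_l=\mathrm{Re}\,S_{\ge l,\ge l}$. For a complex vector $v$ on the blocks $<l$, define
$$J_lv=\big(v,\,-iR_l^{-1}\mathrm{Im}(S_{\ge l,<l}v)\big),\qquad J_{L+1}=I.$$
Thus $J_lv$ is the unique extension of $v$ such that, on the blocks $\ge l$, the vector $J_lv$ is imaginary and $SJ_lv$ is real.

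**Lemma 5.** *W.h.p., $A\succ0$ and (7) imply the following for all $l\le L$ and all $v$ supported on $I_l$:*

1. *$R_l\succ0$, $\|R_l^{-1}\|\lesssim1/r_l$, $\|R_l^{-1}\|_F^2=O(n)$ and $\|J_l\|\lesssim1$;*
2. *$(J_{l+1}v)^*S(J_{l+1}v)\ge\frac\theta4r_l\|v\|^2$;*
3. *$|(\Pi y)^*J_{l+1}v|\lesssim2^{l/2}\|v\|$ if $l<L$.*

*Proof.* For $l=L$ we have $S_{LL}\succeq\frac\theta4I$. We proceed downward. To prevent the factors $n^{o(1)}$ from accumulating, we assume only that $R=R_{l+1}$ is positive definite and $\|R^{-1}\|\le n^{1/10}/r_l$.

The forms $R$ and $A$ agree on the vectors in the domain of $R$ that are orthogonal to $\mathbf 1$, $\mathrm{Re}\,y$ and $\mathrm{Im}\,y$. Interlacing gives
$$\mathrm{tr}R^{-p}\le\mathrm{tr}A^{-p}+3\|R^{-1}\|^p\qquad(p=1,2).$$
So $\|R^{-1}\|_F^2=O(n)$, and (1) gives $\|J_{l+1}\|\lesssim1$.

The left side of item 2 equals $v^*S_{ll}v-b^\top R^{-1}b$. Here $b=\frac{\varepsilon}{\sqrt{2n}}\mathsf G(\mathrm{Re}\,v,\mathrm{Im}\,v)$, and $\mathsf G$ is standard Gaussian, has $2^{l+1}$ columns and is independent of $R$. By (1),
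$$b^\top R^{-1}b\le(\chi+o(r_l))\|v\|^2.$$
By (7), $S_{ll}\succeq(\chi+\frac\theta2r_l-o(r_l))I$. This proves item 2.

Block inversion gives $R_l^{-1}=R^{-1}+\tilde J\hat R^{-1}\tilde J^\top$, where $\tilde Js=-iJ_{l+1}(is)$ for $s\in\mathbb R^{I_l}$. The Schur complement $\hat R$ is at least $\frac\theta4r_lI$ by item 2. Summing the increments gives $\|R_l^{-1}\|\lesssim1/r_l$, which closes the induction.

Let $q$ be the real or imaginary part of $\Pi y$; its entries are bounded by $2$. By (1), the functional $v\mapsto q^\top J_{l+1}v$ has norm $\lesssim2^{l/2}(1+\|R^{-1}q\|/\sqrt n)$. Block inversion then gives
$$\|R_l^{-1}q\|\le\|R^{-1}q\|+n^{o(1)}\sqrt k\,(1+\|R^{-1}q\|/\sqrt n).$$
Hence $\|R_l^{-1}q\|=O(\sqrt n)$ for all $l$, and item 3 follows. ∎

### 5.2 The certificate

*Proof of Theorem 1(1).* To remove the global phase, put
$$u_0=\mathbf 1^\top u/n,\qquad\eta=\Pi u,\qquad\zeta=\bar u_0\eta,\qquad\beta=1-|u_0|^2=\|\eta\|^2/n .$$
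On $\mathcal B_\infty^n$ we have
$$2\,\mathrm{Re}\,\zeta_j=\beta-|\eta_j|^2,\qquad|\eta_j|^2=|\zeta_j|^2+\beta|\eta_j|^2,\qquad4-|\eta_j|^2=|u_j+u_0|^2+2\beta,\tag{16}$$
and
$$f=\zeta^*S\zeta-|(\Pi y)^*\zeta|^2/n+\beta f.$$

Let $\zeta^{(l)}=J_l\zeta_{<l}$. On $I_l$, write $\zeta^{(l)}=it_l$ and $S\zeta^{(l)}=w_l$, with $t_l,w_l$ real, and set $e_l=\zeta_l-it_l$. Then $\zeta^{(l+1)}=\zeta^{(l)}+J_{l+1}e_l$. Telescoping gives
$$\zeta=\sum_lJ_{l+1}e_l,\qquad\zeta^*S\zeta=\sum_l(J_{l+1}e_l)^*S(J_{l+1}e_l)+2w^\top\mathrm{Re}\,\zeta .$$

Put $\mathcal Q=\sum_{l\le L}r_l\|e_l\|^2$. Lemma 5(3) and (7) give $|(\Pi y)^*\zeta|^2/n\preceq o(1)\mathcal Q$. Also $f\succeq\frac\theta4\|\eta\|^2-\theta\|\eta_{<L}\|^2$. By Lemma 5(2) and (16),
$$f\succeq\tfrac\theta5(\mathcal Q+n\beta^2)-\sum_jw_j|\zeta_j|^2-\beta\sum_jw_j|\eta_j|^2-\theta\beta\|\eta_{<L}\|^2+\beta\,\mathbf 1^\top w.\tag{17}$$
We show that each of the four error terms is bounded by $o(1)(\mathcal Q+n\beta^2)$.

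**Decomposition by scale.** Let $l_*$ be the least $l$ with $r_l\ge n^{-1/4}$. Define
$$v_m=J_{m+1}e_m\quad(m<l_*),\qquad v_m=(\zeta-\zeta^{(l_*)})|_{I_m}\quad(l_*\le m<L).$$
Then $\zeta_{<l}=\sum_{m<l}(v_m)_{<l}$ for $l\le L$, and $\|e_m\|^2,\|v_m\|^2\lesssim2^m$ for $m<L$.

Condition on $S_{\ge l,\ge l}$. The real-linear maps sending $\zeta_{<l}$ to $t_l$ and to $w_l/r_l$ are then centered and jointly Gaussian, with covariance $\lesssim1/(nr_l^2)$. This follows from Lemma 5(1) and the bound $\|\mathrm{Im}(S_{l,\ge l})R_l^{-1}\|\lesssim1$. That bound is immediate for $l=L$. For $l<L$ it follows from (1), because $\mathrm{Im}\,G$ is independent of $R_l$.

In particular, the map $\zeta_{<m}\mapsto t_m$ has norm $\lesssim\sqrt{k/n}$ for $m<L$. For $m\ge l_*$, the vector $v_m-e_m$ is $i$ times the image of $v_{l_*}+\dots+v_{m-1}$ under this map. Since $k/n\le n^{-\delta}r_{l_*}$, we obtain
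$$\sum_mr_m\|v_m\|^2\lesssim\mathcal Q.$$
Thus $U=\sum_m\|v_m\|^2$ satisfies $U^2\lesssim k\mathcal Q$, and
$$\beta U\lesssim n^{-1/8}(\mathcal Q+n\beta^2).\tag{18}$$

**The first error term.** Apply Lemma 4 on each block $I_l$, with $K=2^l$, $N=nr_l^2$ and $\rho_m=r_m/r_l$. We have $K^2/N^{3/2}=k^2r_l/n^{3/2}\le\kappa$ and $K/N=k/n\le\kappa$. Condition (a) holds for $m\ge l_*$. Condition (b) holds for $m<l_*$, because $K^3\rho_m/N^2=k^3r_lr_m/n^2\le n^{-3\delta}$. Multiplying by $r_l$ and summing over $l$ gives
$$\sum_jw_j|\zeta_j|^2\lesssim\kappa^{1/4}\mathcal Q+\kappa^{-1/4}\beta U,$$
which suffices by (18).

**The second and third terms.** We have $\|w\|^2\lesssim U$. By (16),
$$\beta\sum_jw_j|\eta_j|^2\lesssim\kappa^{1/4}n\beta^2+\kappa^{-1/4}\beta U,\qquad\beta\|\eta_{<L}\|^2\lesssim\beta U+k\beta^2 .$$

**The last term.** By the covariance bound, $\mathbf 1^\top w$ is a real-linear form in $\zeta_{<L}$ of norm $\lesssim\sqrt k$. Write $\beta=\beta^2+\|\zeta\|^2/n$. First, $\pm\beta^2\mathbf 1^\top w\lesssim k\beta^2$.

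Next, expand $\|\zeta\|^2\mathbf 1^\top w/n$ using $\zeta=\sum J_{m+1}e_m$. Each of the $O(L^3)$ terms is a linear form times a bilinear form in three vectors $e_m,e_{m'},e_{m''}$. Order them so that $m\ge m'\ge m''$; then $m''<L$. By Cauchy–Schwarz, the term, with either sign, is
$$\lesssim\frac knr_m\|e_m\|^2+\frac{\|e_{m'}\|^2\|e_{m''}\|^2}{nr_m}\lesssim\frac kn\mathcal Q .$$

All the certificates used have degree at most eight in $u$. Hence (17) gives $f\succeq0$. ∎

## 6 Lower bounds from planted models

That low-degree indistinguishability should obstruct semidefinite relaxations is the principle behind pseudo-calibration [5, 12]. Approximating PSD factorizations by low-degree squares, with entropy as the measure of progress, is due to Lee, Raghavendra and Steurer [16]. We prove the Gaussian version that we need.

Let $Z$ be a standard Gaussian vector, and let $P_s$ be the Ornstein–Uhlenbeck semigroup. The $L^r$ norm of a matrix function is the $L^r$ norm of its Frobenius norm. We use Nelson's inequality $\|P_sF\|_{1+e^{2s}}\le\|F\|_2$.

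**Lemma 6.** *Let $Q(Z)$ be PSD of order $N$, with $\|Q\|_2\le1$. Let $u>0$, let $\ell\ge\max(1,\log N)$ be an integer, and put $s=21\ell^2u$. Then*
$$P_sQ=Q'+\sum_iP_{t_i}\big[(P_uA_i)^2\big],$$
*where $t_i\ge0$, the $A_i$ are Hermitian, $\sum\|A_i\|_2^2\le2\sqrt N$, and $\|Q'\|_{4/3}\le e^{-\ell/2}$.*

*Proof.* Put $Q_0=Q$, $A_i=Q_i^{1/2}$ and $a_i=\mathbb E\,\mathrm{tr}Q_i$. If $\|P_uA_i\|_2^2\ge a_i/2$, set $Q_{i+1}=P_uQ_i-(P_uA_i)^2$. This is a conditional variance, so it is PSD, and $a_{i+1}\le a_i/2$. Otherwise set $Q_{i+1}=P_uQ_i$. In both cases $0\preceq Q_i\preceq P_{iu}Q$, so $\|Q_i\|_2\le1$.

For PSD matrices $a,b$, their spectral decompositions and the scalar inequality give
$$\mathrm{tr}(a\log a-a\log b-a+b)\ge\|\sqrt a-\sqrt b\|_F^2.$$
Take $a=Q_i(Z')$ and $b=P_uQ_i(Z)$, where $Z'$ is $e^{-u}$-correlated with $Z$. With $h(Q)=\mathbb E\,\mathrm{tr}(Q\log Q)$, we get
$$h(Q_i)-h(P_uQ_i)\ge\mathbb E\|A_i(Z')-P_uA_i(Z)\|_F^2=a_i-\|P_uA_i\|_2^2.$$
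So a step of the second kind lowers $h(Q_i/a_i)$ by at least $1/2$.

While $a_i\ge e^{-\ell}$, Jensen's inequality places $h(Q_i/a_i)$ in $[-\log N,2\ell]$. There are therefore at most $6\ell$ consecutive steps of the second kind. Since $a_0\le\sqrt N$, at most $3\ell$ steps of the first kind bring $a_i$ below $e^{-\ell}$. Take $Q'=Q_{21\ell^2}$ and interpolate between its $L^1$ and $L^2$ norms. ∎

**Proposition 7.** *Let $b\to\infty$, and let $Z$ have dimension $b^{O(1)}$. Let $(Z^\circ,\omega)$ be a random pair, with $\omega$ in a finite set. Suppose that*
$$|\mathbb E\,\psi(\omega)F(Z^\circ)|\le O(1)\,b^{-t}\|\psi\|_\infty\|F\|_2\tag{19}$$
*for all $\psi$ and all $F$ in the $t$th Wiener chaos, $t\le b^2$. Let $R(Z,\omega)$ be quadratic in $Z$, with $|R|\le b^{O(1)}(1+\|Z\|^2)$, and let $0\le\phi(Z)\le1$. If*
$$R(Z,\omega)-\phi(Z)=\mathrm{tr}\big(Q(Z)M(\omega)\big)$$
*with PSD factors of order $N\le\exp(b^{1/5})$, then for some $s=O(b^{-1/2})$,*
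$$\mathbb E\phi(Z)\le\mathbb E(P_sR)(Z^\circ,\omega)+o(1).$$

*Proof.* Restrict to the joint range of the $M(\omega)$. Choose a convex combination of them with maximal determinant, and make it the identity by a congruence. First-order optimality gives $\mathrm{tr}M(\omega)\le N$. Moreover $\mathrm{tr}Q(Z)\le\max_\omega R(Z,\omega)$, so $\|Q\|_2\le b^{O(1)}$. Taking $Q(Z)$ of minimal norm makes it measurable.

Let $\Lambda[\psi]$ be the polynomial of degree at most $b^2$ that represents the functional in (19). By (19) and Nelson's inequality,
$$\|\Lambda[1]-1\|_2=O(1/b),\qquad\|\Lambda[M]\|_{3b}=O(N^2).$$
The functional $\mathcal L(F)=\mathbb E\,\mathrm{tr}(F\Lambda[M])$ is nonnegative on PSD-valued polynomials of degree at most $b^2$.

Apply Lemma 6 to $Q/\|Q\|_2$, with $u=1/b$ and $\ell=\lceil b^{1/4}\rceil$. Let $B_i$ be the truncation of $P_uA_i$ at degree $b^2/2$. Nelson's inequality gives $\|P_uA_i-B_i\|_{1+e^u}\le e^{-b/4}\|A_i\|_2$. Hence
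$$\|(P_uA_i)^2-B_i^2\|_{(1+e^u)/2}\le2e^{-b/4}\|A_i\|_2^2.$$
The conjugate exponent is at most $3b$, and $\mathcal L(P_{t_i}[B_i^2])\ge0$. Hölder's inequality yields
$$\mathcal L(P_sQ)\ge-b^{O(1)}N^2\big(e^{-\ell/2}+\sqrt Ne^{-b/4}\big)=-o(1).$$
Finally, $\mathcal L(P_sQ)=\mathbb E(P_sR)(Z^\circ,\omega)-\mathbb E[\Lambda[1]P_s\phi]$, and the last expectation is $\mathbb E\phi+O(1/b)$. ∎

## 7 Failure of all small relaxations

We now assume $\lambda^2\le(\frac14-\delta_0)\log n$, for a fixed $\delta_0>0$. Rotating $\mathcal K$, we may take $c=\mathbf 1$. In this section
$$H=C/(\sigma\sqrt n)=\tfrac\lambda n\mathbf 1\mathbf 1^\top+W.$$

### 7.1 An upper bound on the optimum

Let $g$ be a standard complex Gaussian, and let $\mu$ attain
$$\Phi=\max_{0\le\mu\le\lambda}\big(2\,\mathbb E|\mu+g|-\mu^2/\lambda\big).$$
We claim that w.h.p.
$$\mathrm{opt}(H)\le n\Phi+n^{1/2+o(1)}.\tag{20}$$

Indeed, $\mathrm{opt}(H)$ is the maximum of $x^*Wx+2a\,\mathrm{Re}\,\mathbf 1^\top x-na^2/\lambda$ over $x\in\mathcal B_\infty^n$ and $a\in[0,\lambda]$. For $\varrho=x^*x'/n$, the increment of $x^*Wx$ has variance $2n(1-|\varrho|^2)\le4n(1-\mathrm{Re}\,\varrho)$. The Sudakov–Fernique inequality therefore allows us to replace $x^*Wx$ by $2\,\mathrm{Re}\sum\bar g_jx_j$. This gives
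$$\mathbb E\,\mathrm{opt}(H)\le\mathbb E\max_a\Big(2\sum_j|a+g_j|-na^2/\lambda\Big)\le n\Phi+O((1+\lambda)\sqrt n).$$
The last step follows by integrating the derivative in $a$ of the centered sum. Gaussian concentration gives (20).

The next lemma, proved in the appendix, measures the gain from allowing coordinates to move inside the unit disc.

**Lemma 8.** *There is an absolute constant $C_2$ such that the following holds for all $\mu\ge0$, with $B=(2+\mu)^{C_2}$. There is a $B$-Lipschitz map $\varphi$ from $\mathbb C$ to the unit disc such that $s=\sqrt{1-|\varphi|^2}$, $p=\mathbb Es(g)^2$ and $q=1-p$ satisfy:*

1. *$p\ge e^{-\mu^2}/B$, $q\ge1/B$, and $s^2\ge p/B$ everywhere;*
2. *$\mathbb E(|\partial\varphi|^2+|\bar\partial\varphi|^2)\le(1-1/B)q$;*
3. *$\mathbb E\,\mathrm{Re}\big((\mu+\sqrt q\,\bar g)\varphi(g)\big)+\sqrt p\,\mathbb Es(g)\ge\mathbb E|\mu+g|+p/B$.*

Fix this $\varphi$. Note that $B=n^{o(1)}$, and put
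$$\Delta=np/B\ge n^{3/4+\delta_0-o(1)},\qquad b=\lceil n^{\delta_0/10}\rceil,\qquad k=\lceil np/b^6\rceil .$$

### 7.2 A center and a Gaussian subspace

**Lemma 9.** *On an extension of the probability space, there are a $\sigma$-field $\mathcal F$, a vector $x$ with entries in the range of $\varphi$, and a standard complex Gaussian $n\times k$ matrix $Z$ with the following properties. The vectors $x$ and $Hx$ are $\mathcal F$-measurable, and $Z$ is independent of $\mathcal F$. With $S=\mathrm{Diag}(\sqrt{1-|x_j|^2})$ and $\nu=\|S\|_F$, w.h.p. $\nu^2=(1+o(1))np$, $\|SZ\|=O(\nu)$, and*
$$x^*Hx+\lambda_{\min}(Z^*SWSZ)\ge n\Phi+(2-o(1))\Delta.\tag{21}$$

*Proof.* We use Gaussian conditioning, following Bolthausen [6]. Choose orthonormal vectors $e_1,e_2,\dots$ adaptively, and reveal $We_t$ at step $t$. Let $g_t$ be the projection of $\sqrt nWe_t$ orthogonal to $e_1,\dots,e_t$, plus a fresh standard Gaussian vector in their span. Each $g_t$ is standard Gaussian and independent of the past.

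Collect the first $m$ of these vectors into matrices $E$ and $G$. The Hermitian matrix $\sqrt nE^*WE-E^*G-G^*E$ has independent centered Gaussian entries of bounded variance. So, for $m\to\infty$, w.h.p.
$$\|E^*WE-n^{-1/2}(E^*G+G^*E)\|=O(\sqrt{m/n}).\tag{22}$$

**The center.** Let $T=\lceil B\log^2n\rceil$, choose $e_1$ arbitrarily, and put $\alpha_1=(1,0,\dots,0)\in\mathbb C^T$. Given a unit vector $\alpha_t$ supported on the first $t$ coordinates, set $x_{t+1}=\varphi(G\alpha_t)$ entrywise. Choose $e_{t+1}$ so that $x_{t+1}$ lies in the span of $e_1,\dots,e_{t+1}$, and define $\alpha_{t+1}$ by $x_{t+1}=\|x_{t+1}\|E\alpha_{t+1}$.

Consider the coordinate averages of
$$\overline{\varphi(G\alpha)}\varphi(G\alpha'),\qquad\overline{G\alpha}\,\varphi(G\alpha),\qquad\varphi(G\alpha),\qquad s(G\alpha).$$
They are within $n^{-1/2+o(1)}$ of their means, uniformly over unit $\alpha,\alpha'$. This follows from sub-Gaussian concentration and a net of size $e^{O(T\log n)}$.

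Expand $\varphi$ in orthonormal complex Hermite polynomials, with coefficients $\varphi_{ij}$. Then $c_t=\alpha_t^*\alpha_{t+1}$ satisfies
$$c_{t+1}=q^{-1}\sum_{i,j}|\varphi_{ij}|^2c_t^i\bar c_t^{\,j}+O(n^{-1/2+o(1)}).$$
Lemma 8(2) says that $\sum(i+j)|\varphi_{ij}|^2\le(1-1/B)q$. Hence
$$|1-c_{t+1}|\le(1-1/B)|1-c_t|+n^{-1/2+o(1)},$$
and so $\|\alpha_T-\alpha_{T-1}\|\lesssim n^{-1/4}$.

Let $x=x_T$, and let $\mathcal F$ be the information after step $T$. Using (22) and $\frac\lambda n|\mathbf 1^\top x|^2\ge2\mu\,\mathrm{Re}\,\mathbf 1^\top x-n\mu^2/\lambda$, we get
$$x^*Hx\ge2n\,\mathbb E\,\mathrm{Re}\big((\mu+\sqrt q\,\bar g)\varphi(g)\big)-n\mu^2/\lambda-n^{3/4+o(1)}.\tag{23}$$
Also, $\nu^2$ and $\mathrm{tr}S$ are within $n^{1/2+o(1)}$ of $np$ and $n\mathbb Es$, respectively.

**The subspace.** Continue with $b^2+1$ blocks $E_t$ of $k$ vectors each, with associated Gaussian blocks $G_t$. Choose $E_1$ arbitrarily. Let $E_{t+1}$ be the polar factor of the projection of $SG_t$ orthogonal to all earlier vectors.

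Since $G_t$ is independent of those $O(b^2k)$ vectors, (1) gives
$$\|E_{t+1}-SG_t/\nu\|\lesssim b\sqrt k/\nu=O(b^{-2}).$$
Put $Z=b^{-1}\sum_{t\le b^2}G_t$. The isometry $b^{-1}\sum_{t\le b^2}E_{t+1}$ is within $n^{o(1)}/b$ of $SZ/\nu$. Its associated Gaussian block $b^{-1}\sum_{t\le b^2}G_{t+1}$ is within $O(\sqrt n/b)$ of $Z$. By (22), and by (1) applied to $Z^*SZ$,
$$\Big\|Z^*SWSZ-\frac{2\nu\,\mathrm{tr}S}{\sqrt n}I\Big\|\lesssim\nu^2/b .$$
Thus $\lambda_{\min}(Z^*SWSZ)\ge2n\sqrt p\,\mathbb Es-o(\Delta)$. Adding (23) and applying Lemma 8(3) proves (21). ∎

### 7.3 Planting a feasible point

We plant a point of $\mathcal B_\infty^n$ near $x+\mathrm{range}(SZ)$. Planting in a random subspace follows [3, 10], and hiding the planted vector by matching moments follows [9].

Condition on $\mathcal F$. Write $x_j=a\vartheta$, with $0\le a<1$ and $|\vartheta|=1$. Let $u_j$ take the values $\vartheta,-\vartheta,i\vartheta,-i\vartheta$ with probabilities
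$$\tfrac14(1+a)^2,\qquad\tfrac14(1-a)^2,\qquad\tfrac14(1-a^2),\qquad\tfrac14(1-a^2),$$
independently over $j$. Define $\xi$ by $u=x+S\xi$. Then $\mathbb E\xi_j=\mathbb E\xi_j^2=0$, $\mathbb E|\xi_j|^2=1$ and $|\xi_j|\le2\sqrt{B/p}$.

Let $\xi'$ be an independent copy of $\xi$, let $\beta_j$ be independent Bernoulli variables with mean $b^{-3}$, and put
$$w_j=(\xi_j-b\beta_j\xi_j')/\sqrt{1+1/b}.$$
The third moments cancel, so $w_j$ has the standard complex Gaussian moments up to order three. Moreover, $\mathbb E|w_j-\xi_j|^2=O(1/b)$ and $|w_j|\le\Xi:=4b\sqrt{B/p}$.

Let $v$ be independent and uniform on $\{\pm k^{-1/2}\}^k$, and put $\omega=(\xi,w,v)$. With $\tilde Z$ a fresh standard Gaussian matrix, define
$$Z^\circ=wv^\top+\tilde Z(I-vv^\top).$$

**Lemma 10.** *The pair $(Z^\circ,\omega)$ satisfies (19).*

*Proof.* Let $h_\alpha$ be the orthonormal Hermite polynomials in the $2n$ real coordinates of $\mathbb C^n$. For $|\psi|\le1$, put $a_\alpha(v)=\mathbb E[\psi h_\alpha(w)\mid v]$.

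Given $\omega$, the matrix $Z^\circ$ is distributed as $Z$ conditioned on $Zv=w$. So the functional in (19) is represented by $\Lambda_t=\mathbb E_v\sum_{|\alpha|=t}a_\alpha(v)h_\alpha(Zv)$. Khintchine's inequality gives
$$\|\Lambda_t\|_2^2=\mathbb E_{v,v'}(v^\top v')^t\sum_{|\alpha|=t}a_\alpha(v)\overline{a_\alpha(v')}\le(t/k)^{t/2}\max_v\sum_{|\alpha|=t}|a_\alpha(v)|^2 .$$

Put $\tau=n^{-1/4}/\Xi$, so that $\tau\Xi^2=o(1)$. Let $\Gamma_j$ be the Gram matrix of the variables $\tau^{|\alpha|/2}h_\alpha(w_j)$, for $\alpha\in\mathbb N^2$. We use the bound $|h_\alpha(z)|\le(O(1)(1+|z|))^{|\alpha|}$.

The $(0,0)$ entry of $\Gamma_j$ is $1$, and its other diagonal entries sum to $O(\tau)$. By moment matching, the rest of its first row has squared norm at most
$$\sum_{r\ge4}O(\tau)^r\,\Xi^{2r-4}=O(\tau^4\Xi^4)=O(1/n).$$
Hence $\|\Gamma_j\|\le1+O(1/n)$. By independence,
$$\sum_\alpha\tau^{|\alpha|}|a_\alpha(v)|^2\le\prod_j\|\Gamma_j\|=O(1).$$

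Thus $\|\Lambda_t\|_2^2\le O(1)\,(t/(k\tau^2))^{t/2}$. Finally, $k\tau^2\ge n^{1/2-o(1)}p^2b^{-8}\ge b^6$ and $t\le b^2$. ∎

*Proof of Theorem 1(2).* Take $\delta=\delta_0/100$. We may assume that the $\mathcal F$-measurable bounds $\nu^2=(1+o(1))np$ and $\|Hx\|^2\lesssim n$ hold. For a large constant $C_3$, put
$$R(Z,\omega)=\frac{C_3}{\Delta^2}\Big(|x^*HS\xi|^2+\nu^2\|S(\xi-Zv)\|^2\Big).$$
Let $\mathcal A$ be the event that the conclusions of Lemma 9 hold, that $\|W\|\le3$, and that $\mathrm{val}_{\mathcal K}(H)\le n\Phi+\Delta/2$.

Expand $u^*Hu$ with $u=x+S\xi$. In the quadratic part, write $S\xi=SZv+S(\xi-Zv)$ and use $H\succeq W$. By (21), $\|v\|=1$ and Young's inequality, on $\mathcal A$ the function
$$u^*Hu+\Delta R-n\Phi-\tfrac32\Delta$$
is a PSD Hermitian form in $(1,\xi,v)$.

By the factorization theorem for lifts [11], which is semidefinite duality on the minimal face of the lift,
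$$\mathrm{val}_{\mathcal K}(H)-u^*Hu=\mathrm{tr}(Q_HM_u).$$
Here both factors are PSD, their order is at most the size of $\mathcal K$, and $M_u$ does not depend on $H$.

Adding these two expressions and a nonnegative constant gives a PSD factorization of $\Delta(R-1)$ on $\mathcal A$. Off $\mathcal A$, the function $R$ is itself a PSD form in $(\xi,v)$. The factor that depends on $\omega$ is the same in both cases. Averaging conditionally on $Z$, we obtain a PSD factorization of $R-\phi$, with $\phi=\mathbb P(\mathcal A\mid\mathcal F,Z)$. Its order is at most $\exp(n^\delta)+2n+1$.

Now apply Proposition 7 and Lemma 10. Since $Z^\circ v=w$,
$$\mathbb P(\mathcal A\mid\mathcal F)\le O(\Delta^{-2})\big(\|SHx\|^2+\nu^4b^{-1/2}\big)+o(1)=o(1).$$
So w.h.p. $\mathrm{val}_{\mathcal K}(H)>n\Phi+\Delta/2$, which exceeds $\mathrm{opt}(H)+\Delta/4$ by (20). Multiplying by $\sigma\sqrt n$ and using $\mu\le\lambda$ gives the stated gap. ∎

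## 8 Conclusions and future work

Semidefinite relaxations of $\mathrm{CUT}^n_\infty$ of polynomial size can be tight for angular synchronization up to $\sigma=2\sqrt{n/\log n}$, and no further. The fourth lifting already reaches this limit. The perfect rank-one rates reported in [19] at $\sigma=\Theta(\sqrt n)$ therefore cannot persist as $n$ grows. In that regime, Theorem 1(2) shows that every relaxation of polynomial size overestimates the optimum by a constant factor.

We have not determined the thresholds of the second and third liftings, or of the Hermitian second lifting used in [19]. Theorem 1 bounds them from above, and [20] bounds them from below within a constant factor. The width of the critical window also remains open.

## A Proof of Lemma 8

**Large $\mu$.** Put $h=\mu+g$, $\pi=h/\max(|h|,\mu^{-2})$ and $p_0=\mathbb E(1-|\pi|^2)$. Then $p_0=\Theta(\mu^{-4}e^{-\mu^2})$. Set $\tau=\sqrt{p_0}/\mu$ and $\varphi=\sqrt{1-\tau^2}\,\pi$.

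As $\mu\to\infty$, we have $p=(1+o(1))p_0$ and $s\ge\tau$. Also
$$\mathbb E(|\partial\varphi|^2+|\bar\partial\varphi|^2)\le\mathbb E\max(|h|,\mu^{-2})^{-2}=O(\mu^{-2}).$$
This gives items 1 and 2.

Since $|h|(1-|\pi|)\le\mu^{-2}(1-|\pi|^2)$,
$$\mathbb E\,\mathrm{Re}(\bar h\varphi)\ge\mathbb E|h|-(\tfrac12+o(1))p/\mu .$$
Gaussian integration by parts gives $\mathbb E\bar g\varphi=\mathbb E\partial\varphi=(1+o(1))/(2\mu)$. So replacing $g$ by $\sqrt q\,g$ in the first factor costs $(\frac14+o(1))p/\mu$. Finally, $\sqrt p\,\mathbb Es\ge(1-o(1))p/\mu$. The net gain is at least $(\frac14-o(1))p/\mu$, which gives item 3.

**Bounded $\mu$.** For a fixed $\varphi$, both sides of item 3 are continuous in $\mu$. By compactness, it suffices to find, for each $\mu$, a Lipschitz $\varphi$ with $0<q<1$ that satisfies items 2 and 3 strictly with the terms $1/B$ omitted. Multiplying $\varphi$ by a constant slightly below $1$ then bounds $s$ away from zero.

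For $\mu=0$, a small positive constant works, because $\mathbb E|g|=\sqrt\pi/2<1$.

For $\mu>0$ we use a function of the form suggested by the statistical physics analysis in [13]. Put
$$h_t=\mu+\sqrt{1-t}\,g,\qquad r_t=(|h_t|^2+t)^{1/2}.$$
The quantity $\mathbb Er_t^{-2}$ tends to infinity as $t\downarrow0$ and is less than $1$ at $t=1$. Choose $t\in(0,1)$ with $\mathbb Er_t^{-2}=1$, and set $\varphi=h_t/r_t$. Then $s=\sqrt t/r_t$ and $p=t$. Moreover,
$$\mathbb E(|\partial\varphi|^2+|\bar\partial\varphi|^2)=\tfrac{1-t}2\,\mathbb E(r_t^{-2}+t^2r_t^{-6})<q .$$
The left side of item 3 equals $\mathbb Er_t$. Since
$$\frac{d}{dt}\mathbb Er_t=\mathbb E\frac{|h_t|^2}{4r_t^3}>0,$$
it exceeds $\mathbb Er_0=\mathbb E|\mu+g|$. ∎
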